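\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{example}[dfn]{Example}
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}

\newcommand\K{\Bbbk}
\newcommand\Z{{\mathbb Z}}
\newcommand\g{{\mathfrak g}}
\newcommand\s{{\mathfrak s}}
\newcommand\B{{\mathcal B}}
\newcommand\V{{\mathcal V}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Just infinite Lie algebras of finite width]
{Classification of just infinite graded Lie algebras of finite width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to commensurability, the just infinite positively graded Lie algebras of finite width over an algebraically closed field of characteristic zero. Such an algebra has an ideal of finite codimension which is abelian, or a tail of a twisted loop algebra, or a tail of the Witt algebra. This was conjectured by Shalev and Zelmanov. The proof finds relations in the adjoint module that resemble the differentiators of Billig and Futorny, and uses them to construct a subalgebra of finite codimension that contains no tail.
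\end{abstract}

\maketitle

\section{Introduction.}

In 1983 Fialowski \cite{Fi} described the Lie algebras $L=\bigoplus_{n\geq 1}L_n$ of characteristic zero which have one-dimensional components and are generated by $L_1$ and $L_2$. Her list includes the positive parts of the Witt algebra and of two affine algebras. Shalev and Zelmanov \cite{SZ1} later built a coclass theory for graded Lie algebras, modelled on the one for pro-$p$ groups, in which the Witt algebra again plays a distinguished role.

The natural general class consists of the algebras of \emph{finite width}, those for which the dimensions of the $L_n$ are bounded. The place of the simple objects is taken by the \emph{just infinite} algebras, in which every non-zero ideal has finite codimension. Shalev and Zelmanov \cite{SZ2} conjectured that in characteristic zero a just infinite graded Lie algebra of finite width is solvable, or commensurable with the positive part of a loop algebra, or commensurable with the positive part of the Witt algebra.

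The analogous statement for simple $\Z$-graded Lie algebras is a theorem of Mathieu \cite{Mat}. That setting has a component of degree zero, and with it a Cartan subalgebra and roots. A positively graded algebra has none of these.

To our knowledge the conjecture has been established only under additional restrictions. The papers \cite{Fi} and \cite{SZ1} treat width one with two generators, and finite coclass. Millionshchikov \cite{Mil} classified the algebras generated in degree one with $\dim L_n+\dim L_{n+1}\leq 3$. Mart\'\i nez and Zelmanov \cite{MZ2} proved, for arbitrary finite width, that an algebra whose homogeneous elements are all ad-nilpotent is locally nilpotent. The conjecture is false in positive characteristic \cite{CMN}, and it is false for Lie superalgebras of characteristic zero \cite{CP}.

In this paper we prove the conjecture, with no restriction on the width or on the generators.

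Our approach has a parallel in the work of Billig and Futorny \cite{BF} on cuspidal modules over vector fields on a torus. They showed that a bound on weight multiplicities forces certain finite differences of the quadratic expressions $e_ke_s$, the \emph{differentiators}, to vanish. These relations make the $A$-cover, a subspace of the large coinduced module $\Hom(A,M)$, a module of finite rank over the algebra of functions $A$.

We view the adjoint module of $L$ as an analogue of a cuspidal module. Here neither a Witt subalgebra nor an algebra of functions is given, so the theorems of \cite{BF} are not available. The role of $A$ is played by the polynomial ring in a single operator $X=\ad x$. Modulo torsion, $L$ is free of finite rank over this ring. When $x$ has a large enough centralizer, we find a functional $\chi$ on $L$ and relations
\begin{equation}\label{diff}
\sum_i p_i\,\chi\bigl([X^if,f']\bigr)=0,
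\end{equation}
valid up to a bilinear form of finite rank. These are our differentiators. They imply that, for a suitable $\chi$, the functionals $\chi([y,\,\cdot\,])$, $y\in L$, span a finite-dimensional subspace of $L^*$. The stabilizer of $\chi$ is then a subalgebra of finite codimension, and Cartan's classification of primitive Lie algebras can be applied.

Two further arguments complete the proof. If $L$ has a nilpotent element, we obtain a suitable $x$ from a Jordan algebra. If $L$ has no commuting elements of different degrees, we recognize the Witt algebra directly.

Write $L_{\geq N}=\bigoplus_{n\geq N}L_n$. The classification reads as follows.

\begin{thm}[cf.\ Theorem \ref{main}]
Let $L=\bigoplus_{n\geq1}L_n$ be a just infinite Lie algebra of finite width over an algebraically closed field of characteristic zero. Then for some $N$ the graded Lie algebra $L_{\geq N}$ is one of the following:

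$\bullet$ an abelian Lie algebra,

$\bullet$ a tail $\bigoplus_{k\geq N}\s_{k \bmod m}\otimes t^k$ of the loop algebra of a finite-dimensional simple Lie algebra $\s$ with a $\Z/m$-grading,

$\bullet$ a tail of the Witt algebra, with its degrees multiplied by a positive integer.
\end{thm}

Section 2 contains the definitions and three lemmas on algebras of finite width. We obtain the differentiators in Section 3, and use them in Section 4 to construct subalgebras of finite codimension. Nilpotent elements are treated in Section 5. The classification is proved in Section 6.

\section{Lie algebras of finite width and their ideals}

The ground field $\K$ is algebraically closed of characteristic zero. By a graded algebra we mean one of the form $L=\bigoplus_{n\geq 1}L_n$ with finite-dimensional components.

\begin{dfn}
The \emph{width} of $L$ is $\sup_n\dim L_n$. The ideals $L_{\geq n}$ are the \emph{tails} of $L$, and a subspace is \emph{open} if it contains a tail. A graded Lie algebra is \emph{just infinite} if it is infinite-dimensional and all its non-zero graded ideals have finite codimension.
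\end{dfn}

\begin{example}
The positive part $W_+$ of the Witt algebra has a basis $e_k$, $k\geq1$, with $\deg e_k=k$ and $[e_i,e_j]=(j-i)e_{i+j}$. It is just infinite of width one. So is the solvable algebra ${\mathfrak m}_0$, which has the same basis and whose only non-zero brackets are $[e_1,e_i]=-[e_i,e_1]=e_{i+1}$, $i\geq2$.
\end{example}

We shall use some elementary facts without comment. A graded Lie algebra $L$ is finitely generated exactly when $[L,L]$ has finite codimension. In particular just infinite algebras are finitely generated. If $L$ is generated in degrees $\leq c$, then every tail is finitely generated as an ideal. If moreover $\dim L=\infty$, then among any $c$ consecutive components at least one is non-zero.

The top homogeneous components of the elements of an ideal span a graded ideal of the same codimension. Hence in a just infinite algebra every non-zero ideal, graded or not, has finite codimension. A just infinite algebra with a non-zero solvable graded ideal is itself solvable.

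\emph{From here to the end of Section 5, $L$ is a non-solvable just infinite Lie algebra of finite width $d$.} We call $y\in L$ \emph{nilpotent} if $\ad y$ is a nilpotent operator.

\begin{lem}\label{tails}
Every tail of $L$ is just infinite.
\end{lem}

\begin{proof}
By induction it suffices to treat a graded ideal $L'$ with $L=\K y\oplus L'$, where $y$ is homogeneous. The derived series of $L'$ consists of non-zero ideals of $L$, so its terms have finite codimension. Thus $L'$ is finitely generated, and none of its infinite-dimensional quotients is solvable.

Suppose that $L'$ has a non-zero graded ideal $I$ of infinite codimension. Since the tails of $L'$ are finitely generated ideals, we may take $I$ maximal with this property. Then $Q=L'/I$ is just infinite and not solvable. Put $\delta=\ad y$ and
$$I_j=\{z\in L' \mid \delta^iz\in I\text{ for }0\leq i<j\}.$$
These are graded ideals of $L'$, with $I_0=L'$, $I_1=I$ and $[I_j,I_j]\subset I_{2j}$. The map $z\mapsto\delta^jz+I$ identifies $I_j/I_{j+1}$, up to a shift of degrees, with a graded ideal $Q_j$ of $Q$.

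Let $Q$ be generated in degrees $\leq c$. If $Q_0,\dots,Q_{h-1}$ are non-zero, they have finite codimension in $Q$. Counting dimensions in degrees $\leq n$ gives $dn\geq hn/c-O(1)$, so $h\leq cd$. Therefore $I_h=I_{h+1}$ for some $h\geq1$. Then $I_h$ is an ideal of $L$ contained in $I$, so $I_h=0$.

Let $I_j$ be the last non-zero term; here $j\geq1$. For $z,z'\in I_j$ we have $[z,z']=0$, whence
$$0=\delta^{2j}[z,z']\equiv\binom{2j}{j}[\delta^jz,\delta^jz']\pmod I .$$
So $Q_j$ is a non-zero abelian ideal of $Q$, a contradiction.
\end{proof}

An element $c$ with $(\ad c)^2=0$ is called a \emph{sandwich}. By a theorem of Kostrikin and Zelmanov \cite{KZ}, a Lie algebra generated by finitely many sandwiches is nilpotent. The following consequence is also a special case of a result of Grishkov \cite{Gr}.

\begin{lem}\label{sandwich}
$L$ has no non-zero sandwiches.
\end{lem}

\begin{proof}
The top component of a sandwich is a sandwich, so suppose that $c\neq0$ is a homogeneous one. Let $I$ be the ideal generated by $c$. Both $I$ and $[I,I]$ are open. In the completion $\widehat L=\prod L_n$ consider the orbit of $c$ under the group generated by the automorphisms $\exp(\ad y)$. It consists of sandwiches. Its closed span is an ideal, and hence equals the closure $\widehat I$ of $I$. Finitely many elements of the orbit span $\widehat I$ modulo the closure of $[I,I]$, and these generate a dense subalgebra of $\widehat I$. That subalgebra is nilpotent by \cite{KZ}. So $I$ is nilpotent, which is impossible.
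\end{proof}

The next lemma will be applied both to $L$ and to a subquotient of $L$.

\begin{lem}\label{overlap}
Let $\g$ be a graded Lie algebra of finite width and let $x\in\g_p$. Suppose that $X=\ad x$ is locally nilpotent but not nilpotent. Then for every finite set $Y$ of homogeneous elements there is a non-zero homogeneous element commuting with $Y$.
\end{lem}

\begin{proof}
Assume the contrary. Let $w$ be the width of $\g$. Choose $c\geq1$ such that $X^{c+1}Y=0$ and all degrees in $Y$ are at most $c$. Put $h=wp+1$, and fix positive integers $j_1,\dots,j_h$ with $j_{i+1}>c(p+1)j_i$. Let $\ell$ be large compared with these numbers.

There is a non-zero homogeneous $s_0\in\ker X\cap X^\ell\g$. By assumption we can choose $y_j\in Y$ successively so that $s_j=[y_j,s_{j-1}]\neq0$. The Leibniz rule and the formula
$$[y,X^mv]=\sum_i(-1)^i\binom mi X^{m-i}[X^iy,v]$$
show that $X^{cj+1}s_j=0$ and $s_j\in X^{\ell-cj}\g$. Let $z_j$ be the last non-zero term of the sequence $s_j,Xs_j,X^2s_j,\dots$. Then
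$$z_j\in\ker X\cap X^{\ell-cj}\g,\qquad j\leq\deg z_j-\deg s_0\leq c(p+1)j .$$

The elements $z_{j_1},\dots,z_{j_h}$ have distinct degrees, and $w+1$ of these degrees are congruent modulo $p$. Let $n$ be the integer in this residue class with $\deg s_0-p<n\leq\deg s_0$. Since $\ell$ is large, each of the $w+1$ elements can be written as $X^{m_i}v_i$ with $v_i\in\g_n$. The exponents $m_i$ are distinct and $X^{m_i}v_i\neq0=X^{m_i+1}v_i$. So the $v_i$ are linearly independent, contradicting $\dim\g_n\leq w$.
\end{proof}

Since $L$ is finitely generated and has zero centre, we obtain:

\begin{cor}\label{locnil}
If $x\in L$ is homogeneous and $\ad x$ is locally nilpotent, then $x$ is nilpotent.
\end{cor}

\section{Differentiators for the adjoint module}

In this section and the next we fix an element $x\in L_p$ which is not nilpotent, and we put $X=\ad x$.

Regard $L$ as a graded $\K[X]$-module. Its torsion submodule $T$ is a graded subalgebra containing the centralizer of $x$. The quotient $V=L/T$ is a $T$-module, and it is non-zero by Corollary \ref{locnil}. The maps $X:V_n\to V_{n+p}$ are injective, and hence bijective for large $n$, because the width is finite. Thus $V$ is a free $\K[X]$-module of finite rank $r\geq1$. We choose a graded $\K[X]$-submodule $F$ with $L=F\oplus T$ and identify $F$ with $V$.

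Tensor products of $\K[X]$-modules carry the action $X\otimes1+1\otimes X$. A finitely generated torsion module is finite-dimensional. This gives the following observation.

\begin{itemize}
\item[($*$)] If $W$ is a finite-dimensional graded $\K[X]$-module and $F'$ is a finitely generated one, then $W\otimes F'$ is finitely generated. Every degree-preserving $\K[X]$-linear map from a finitely generated graded module to $T$ has finite-dimensional image, and so vanishes in large degrees.
\end{itemize}

Let $U=V/(X-1)V$, and write $v\mapsto\bar v$ for the projection. The space $U$ is $r$-dimensional and $\Z/p$-graded. Each $V_n$ embeds into $U_{n\bmod p}$, and for large $n$ this embedding is onto. If $t\in T_m$ and $X^kt=0$, then
$$\sum_{i=0}^k(-1)^i\binom ki\,\overline{tX^iv}=0\qquad\text{for all }v\in V .$$
So $\overline{tX^jv}$ is a polynomial in $j$, and there is a unique $t(\theta)\in\End(U)[\theta]$ such that
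\begin{equation}\label{symbol}
\overline{tv}=t(n)\bar v\qquad\text{for all $n$ and all }v\in V_n .
\end{equation}
For $t\in T_m$ and $t'\in T_{m'}$ we have
\begin{equation}\label{bracket}
[t,t'](\theta)=t(\theta+m')\,t'(\theta)-t'(\theta+m)\,t(\theta).
\end{equation}
In particular $x(\theta)=1$ and $(Xt)(\theta)=t(\theta)-t(\theta+p)$. If $t$ commutes with $x$, then $t(\theta)$ is constant.

\begin{prp}\label{faithful}
The subalgebra $T$ acts faithfully on $V$.
\end{prp}

\begin{proof}
The kernel $I=\{w\in T \mid [w,L]\subset T\}$ is a graded ideal of $T$, of infinite codimension in $L$. It suffices to prove that $[F,I]\subset I$, for then $I$ is an ideal of $L$ and must be zero.

Let $w\in I$ be homogeneous. The module $W=\K[X]w\subset I$ is finite-dimensional. By ($*$) we have $[W,F_{\geq m}]=0$ for some $m$. Then $W$ also commutes with $[F_{\geq m},F_{\geq m}]$. Hence the map
$$W\otimes F\otimes F\to T,\qquad w'\otimes f\otimes f'\mapsto[w',[f,f']],$$
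factors through $W\otimes\bigl((F\otimes F)/(F_{\geq m}\otimes F_{\geq m})\bigr)$. This module is finitely generated, because $F/F_{\geq m}$ is finite-dimensional. By ($*$) again, $[W,[F,F_{\geq m'}]]=0$ for some $m'\geq m$.

For homogeneous $f\in F$ the element $t=[f,w]$ lies in $T$, and
$$[t,f']=[f,[w,f']]-[w,[f,f']]=0\qquad\text{for all }f'\in F_{\geq m'}.$$
By \eqref{symbol} the polynomial $t(\theta)$ is zero, that is, $t\in I$.
\end{proof}

For $\alpha\in U^*[\theta]$ define $\chi_\alpha\in L^*$ by
$$\chi_\alpha(T)=0,\qquad\chi_\alpha(f)=\alpha(n)(\bar f)\quad\text{for }f\in F_n .$$
We let $\End(U)$ act on $U^*$ on the right. Then for $t\in T_m$ and $y\in L$
\begin{equation}\label{coadj}
\chi_\alpha([t,y])=\chi_{\alpha(\theta+m)t(\theta)}(y).
\end{equation}

Let $\B$ be the space of bilinear forms on $V$ modulo the forms of finite rank. Denote by $b_\alpha\in\B$ the class of the form $(f,f')\mapsto\chi_\alpha([f,f'])$ on $F$. For $b\in\B$ and $s\in\End(V)$ we write $bs^{(1)}$ and $bs^{(2)}$ for the classes of $b(s\,\cdot\,,\cdot\,)$ and $b(\,\cdot\,,s\,\cdot\,)$. Operators of finite rank act on $\B$ by zero.

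For $t\in T_m$ the projection of $[t,F]$ to $T$ is finite-dimensional, by ($*$) applied to $\K[X]t\otimes F$. So the Jacobi identity and \eqref{coadj} give
\begin{equation}\label{ward}
b_{\alpha(\theta+m)t(\theta)}=b_\alpha t^{(1)}+b_\alpha t^{(2)} .
\end{equation}

A non-zero polynomial $P(X)=\sum p_iX^i$ is injective on $V$ and has finite-dimensional cokernel. It is therefore invertible modulo operators of finite rank. So the differentiator relation \eqref{diff}, which says that $b_\alpha P(X)^{(1)}=0$, is equivalent to $b_\alpha=0$. We now show that such a relation exists.

\begin{thm}\label{differentiator}
Suppose that one of the following conditions holds:

{\rm (a)} the centralizer of $x$ is infinite-dimensional;

{\rm (b)} $x$ commutes with a homogeneous element $u$ of degree $q\neq p$ which is not nilpotent.

\noindent Then $b_\alpha=0$ for some non-zero $\alpha\in U^*$.
\end{thm}

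\begin{proof}
By the preceding remark the algebra $\End_{\K[X]}(V)\otimes_{\K[X]}\K(X)$ acts on $\B$ through each of the two arguments, and the two actions commute. They preserve
$$\B'=\{b\in\B \mid bX^{(1)}+bX^{(2)}=b\}.$$
This is a vector space over the field $\K(z)$, on which $X^{(1)}$ acts as $z$ and $X^{(2)}$ as $1-z$. Formula \eqref{ward} with $t=x$ shows that $b_\alpha\in\B'$ for all $\alpha\in U^*$.

\emph{Case} (a). Choose $m_0$ such that the centralizer has non-zero components in infinitely many degrees $m_0+kp$. Let $E$ be the finite-dimensional space of $\K[X^{\pm1}]$-linear endomorphisms of $V[X^{-1}]$ of degree $m_0$. Each $e\in E$ induces an operator $\bar e$ on $U$, and $\bar e\neq0$ if $e\neq0$. A non-zero element $s$ of the centralizer of degree $m_0+kp$ acts on $V$ as $X^ke$ with $e\in E$. Here $s(\theta)=\bar e$, and $e\neq0$ by Proposition \ref{faithful}. For $\alpha\in U^*$, equation \eqref{ward} becomes
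\begin{equation}\label{three}
b_{\alpha\bar e}=z^k\,b_\alpha e^{(1)}+(1-z)^k\,b_\alpha e^{(2)} .
\end{equation}

As $\alpha$ runs over $U^*$ and $e$ over $E$, the vectors $b_{\alpha\bar e}$, $b_\alpha e^{(1)}$, $b_\alpha e^{(2)}$ stay in a finite-dimensional $\K$-subspace of $\B'$. So their $\K(z)$-span has a basis in which all their coordinates are polynomials of degree at most $c$, for some fixed $c$. Take $s$ with $k>2c+1$. Each coordinate of \eqref{three} has the form
$$f_0=z^kf_1+(1-z)^kf_2,\qquad\deg f_i\leq c .$$
Differentiating $c+1$ times gives $z^{k-c-1}g_1+(1-z)^{k-c-1}g_2=0$ with $\deg g_i\leq c$. As $k-c-1>c$, we get $g_1=g_2=0$. Thus $z^kf_1$ and $(1-z)^kf_2$ have degree at most $c$, so $f_1=f_2=0$ and $f_0=0$. We conclude that $b_{\alpha\bar e}=0$ for all $\alpha\in U^*$. Since $\bar e\neq0$, this proves the claim.

\emph{Case} (b). Put $\sigma=u(\theta)\in\End(U)$. If $\sigma$ were nilpotent, $u$ would act nilpotently on $V$. By Proposition \ref{faithful}, $\ad u$ would then be nilpotent on $T$ as well, and hence on $L$. So there is a non-zero $\alpha\in U^*$ with $\alpha\sigma=c\alpha$ and $c\neq0$. By \eqref{ward},
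$$b_\alpha u^{(1)}+b_\alpha u^{(2)}=c\,b_\alpha .$$
The endomorphism $X^{-q}u^p$ of $V[X^{-1}]$ has degree zero and induces $\sigma^p$ on $U$. Therefore $\prod_i(u^p-c_iX^q)=0$ on $V$, where $c_1,\dots,c_r$ are the eigenvalues of $\sigma^p$.

Suppose that $b_\alpha\neq0$. The commuting $\K(z)$-linear operators $u^{(1)}$ and $u^{(2)}$ generate from $b_\alpha$ a finite-dimensional $\K(z)$-space. Over the algebraic closure of $\K(z)$ they have a common eigenvector there, and its eigenvalues satisfy
$$\lambda_1+\lambda_2=c,\qquad\lambda_1^p=c_iz^q,\qquad\lambda_2^p=c_j(1-z)^q$$
for some $i,j$. Put $\gamma=q/p$. Differentiation in $z$ gives
$$\lambda_1'=\gamma\lambda_1/z,\qquad \lambda_2'=-\gamma\lambda_2/(1-z),\qquad \lambda_1'+\lambda_2'=0 .$$
It follows that $\lambda_1=cz$, and then $c=\gamma c$. This is impossible, since $c\neq0$ and $\gamma\neq1$.
\end{proof}

\section{Subalgebras of finite codimension}

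We keep the notation of Section 3. Our aim is the following statement.

\begin{thm}\label{subalgebra}
Under the hypotheses of Theorem \ref{differentiator}, $L$ has a subalgebra of finite codimension which is not open.
\end{thm}

Theorem \ref{differentiator} controls the form $\chi_\alpha([\,\cdot\,,\cdot\,])$ on $F\times F$. To control it on $T\times F$ we need a bound on the degrees of the polynomials $t(\theta)$. Call a subspace of $U^*$ \emph{stable} if it is preserved by all coefficients of $t(\theta)$, for all homogeneous $t\in T$.

\begin{lem}\label{order}
Let $U_1\subset U^*$ be a minimal non-zero stable subspace. Then the degrees of the polynomials $t(\theta)|_{U_1}$, for homogeneous $t\in T$, are bounded.
\end{lem}

\begin{proof}
By \eqref{bracket}, the homogeneous $t$ with $t(\theta)|_{U_1}=0$ span an ideal of $T$. Let $\g$ be the quotient by this ideal. It is graded of finite width, and $X$ is locally nilpotent on it. For the rest of the proof all polynomials $t(\theta)$ are restricted to $U_1$.

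Suppose that the degrees are unbounded. Since $X$ acts on $t(\theta)$ as a difference operator, it is not nilpotent on $\g$. Choose a finite set $Y$ of homogeneous elements such that the coefficients of the $t(\theta)$, $t\in Y$, act irreducibly on $U_1$. Include in $Y$ the element $x$ and an element $t_0$ with $\deg t_0(\theta)\geq r^2$.

Lemma \ref{overlap} provides a non-zero $s\in\g_m$, $m\geq1$, commuting with $Y$. As $s$ commutes with $x$, the polynomial $s(\theta)$ is a non-zero constant $\sigma$. By \eqref{bracket},
$$\sigma\,t(\theta)=t(\theta+m)\,\sigma\qquad\text{for }t\in Y .$$
So $U_1\sigma$ is preserved by the coefficients of these $t(\theta)$, and $\sigma$ is invertible on $U_1$. Hence $t_0(\theta+jm)=\sigma^jt_0(\theta)\sigma^{-j}$ for all $j\geq0$. Conjugation by $\sigma$ satisfies a polynomial equation of degree at most $r^2$. Therefore these translates span a space of dimension at most $r^2$. But the translates of a polynomial of degree $k$ span a space of dimension $k+1$. This contradicts the choice of $t_0$.
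\end{proof}

\begin{proof}[Proof of Theorem \ref{subalgebra}]
Let $\V=\{\alpha\in U^*[\theta] \mid b_\alpha=0\}$. This space is non-zero by Theorem \ref{differentiator}. If $D$ is the degree operator on $V$, then $b_{\theta\alpha}=b_\alpha D^{(1)}+b_\alpha D^{(2)}$. So $\V$ is closed under multiplication by $\theta$. By \eqref{ward} it is closed under $\alpha\mapsto\alpha(\theta+m)t(\theta)$ for $t\in T_m$, and in particular under the shift $\theta\mapsto\theta+p$.

Taking finite differences, we see that $\V$ contains the leading coefficient of each of its elements, and then by induction all the coefficients. Thus $\V=U_0[\theta]$ for a non-zero stable subspace $U_0\subset U^*$.

Choose a minimal non-zero stable subspace $U_1\subset U_0$ and a non-zero $\alpha\in U_1$. Put $\chi=\chi_\alpha$ and consider the form $\chi([\,\cdot\,,\cdot\,])$ on $L$. It vanishes on $T\times T$. It has finite rank on $F\times F$, because $b_\alpha=0$. It has finite rank on $T\times F$ by \eqref{coadj} and Lemma \ref{order}. Therefore the subalgebra
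$$H=\{y\in L \mid \chi([y,L])=0\}$$
has finite codimension.

Finally, $\chi(Xy)=\chi(y)$ for all $y\in L$, so $\chi$ vanishes on $H$. If $H$ were open, then for every $y$ and large $j$ we would have $\chi(y)=\chi(X^jy)=0$. This is absurd, since $\chi\neq0$.
\end{proof}

\section{Nilpotent elements}

In this section we show that a nilpotent element leads to condition (a) of Theorem \ref{differentiator}.

\begin{thm}\label{nilpotent}
If $L$ has a non-zero homogeneous nilpotent element, then it has a homogeneous element which is not nilpotent and has an infinite-dimensional centralizer.
\end{thm}

We follow Zelmanov's method of passing from nilpotent elements to Jordan algebras. Our notation is such that in a special Jordan algebra
$$R_yz=y\circ z=yz+zy,\qquad U_yz=yzy,\qquad\{y,z,w\}=yzw+wzy .$$
Thus $R_y^2=2U_y+R_{y^2}$.

We recall some standard facts, for which see \cite{McC} and \cite{DM}. Two-generated Jordan algebras are special (Shirshov--Cohn). An identity in three variables which is linear in one of them holds in all Jordan algebras if it holds in the special ones (Macdonald). For $c$ in a Jordan algebra $J$, the \emph{local algebra} $J_c$ is the Jordan algebra $J/\ker U_c$ with the product $\{y,c,z\}$. In $J_c$ the square of $y$ is $U_yc$, and the $U$-operator of $y$ is induced by $U_yU_c$.

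The next lemma is close to results of Mart\'\i nez and Zelmanov \cite{MZ1}, \cite{MZ2}. We give a direct proof.

\begin{lem}\label{jordan}
Let $J\neq0$ be a graded Jordan algebra of finite width in which $U_y\neq0$ for all non-zero homogeneous $y$. Then some homogeneous element of $J$ is not nilpotent.
\end{lem}

\begin{proof}
Let $J$ be a counterexample of minimal width. It has non-zero homogeneous elements $c$ with $c^2=0$.

We claim that for any such $c$ the algebra $J_c$, graded by $\deg y+\deg c$, is again a counterexample. It is non-zero and of finite width. The condition on $U$-operators follows from $U_cU_yU_c=U_{U_cy}$. Let $y$ be homogeneous, and let $y^{(n)}$ be its $n$-th power for the product $\{\cdot,c,\cdot\}$. The subalgebra generated by $c$ and $y$ is special, and in its associative envelope the relation $c^2=0$ gives
$$c\circ(c\circ y)^n=2(cy)^nc=2U_cy^{(n)} .$$
As $c\circ y$ is nilpotent, $y$ is nilpotent in $J_c$. This proves the claim.

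Fix $c$, and choose a homogeneous $y$ which is non-zero with square zero in $J_c$. This means that
$$e=U_cy\neq0,\qquad U_cU_yc=0 .$$
We have $e^2=U_cU_yc^2=0$, so $J_e$ is a counterexample too. Consider the operators $P=R_e$ and $Q=R_yU_c$, both of degree $\deg e$. We shall prove that
\begin{equation}\label{PQ}
P^2=2U_e,\qquad U_cR_yQ=2U_e,\qquad PQ=0 .
\end{equation}
The first equation follows from $e^2=0$. The second follows from $R_y^2=2U_y+R_{y^2}$ and the identity $U_cR_vU_cw=\{U_cv,w,c^2\}=0$.

For the third, let $w\in J$ and $g=U_cw$. We first show that $[R_e,R_g]=0$. Put $\delta=\ad R_c$. For a derivation $D$ of $J$ we have $\delta D=-R_{Dc}$. The derivation $\delta R_v=[R_c,R_v]$ sends $c$ to $2U_cv$, so $\delta^2R_v=-2R_{U_cv}$. The linearized Jordan identity for the triple $c,\,c,\,c\circ v$ reads
$$2[R_c,R_{c\circ(c\circ v)}]+[R_{c\circ v},R_{c\circ c}]=0,$$
and it gives $\delta^3R_v=0$. Hence $\delta^4$ kills all derivations, and
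$$0=\delta^4[R_y,R_w]=6[\delta^2R_y,\delta^2R_w]=24[R_e,R_g].$$
Also $e\circ g=U_c\{y,c^2,w\}=0$. Therefore $2\{e,g,y\}=(e\circ g)\circ y+[R_e,R_g]y=0$. By Macdonald's theorem $\{e,y,g\}=\{U_cU_yc,w,c\}=0$. So
$$PQw=e\circ(y\circ g)=\{e,y,g\}+\{e,g,y\}=0,$$
and \eqref{PQ} is proved.

Let $\mu\geq1$ be the width of $J_e$. Some component $J_n$ has a $\mu$-dimensional subspace $J'$ on which $U_e$ is injective. Suppose that $Pw+Qw'=0$ with $w,w'\in J'$. Applying $P$ we get $w=0$, and applying $U_cR_y$ we then get $w'=0$. Thus $\dim J_{n+\deg e}\geq2\mu$. So $J_e$ has smaller width than $J$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilpotent}]
Kostrikin's descent lemma \cite{Ko} states that in characteristic zero, if $(\ad a)^n=0$ and $n\geq4$, then every $a'\in(\ad a)^{n-1}L$ satisfies $(\ad a')^{n-1}=0$. Applying it repeatedly, we find a non-zero homogeneous $a$ with $(\ad a)^3=0$.

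By \cite{FGG}, the subspace $N=\ker(\ad a)^2$ is an ideal for the product $y\circ z=[[y,a],z]$, and $J=L/N$ is a Jordan algebra. Moreover, if $L$ has no non-zero sandwiches, then $U_y\neq0$ for all non-zero $y\in J$. In view of Lemma \ref{sandwich}, the algebra $J$, graded by $\deg y+\deg a$, satisfies the hypotheses of Lemma \ref{jordan}. Let $b\in J$ be homogeneous and not nilpotent, and let $b_j\in L$ be a homogeneous representative of $b^j$.

The normalizer ${\mathfrak p}$ of $N$ in $L$ is a graded subalgebra acting on $J$. Let $\bar{\mathfrak p}$ be its image in $\End(J)$. The element $[b_j,a]$ lies in ${\mathfrak p}$ and acts as $R_{b^j}$. Put $x=[b_1,a]$ and $X=\ad x$. Since $R_b$ is not nilpotent, neither is $x$. The operators $R_{b^j}$ are non-zero, have distinct degrees and commute with $R_b$. So $X$ has an infinite-dimensional kernel on $\bar{\mathfrak p}$, and $\bar{\mathfrak p}$ is not a finitely generated $\K[X]$-module.

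Suppose that the centralizer of $x$ is finite-dimensional. Then $X$ is injective on a tail of $L$. As the width is finite, $L$ is then a finitely generated $\K[X]$-module, and so is its subquotient $\bar{\mathfrak p}$. This is a contradiction.
\end{proof}

\section{Classification of just infinite Lie algebras of finite width}

We first characterize the tails of the Witt algebra and of the loop algebras, and then show that there are no other non-solvable cases. By a \emph{commuting pair} we mean two non-zero homogeneous elements of different degrees whose bracket is zero.

\smallskip
\emph{The Witt algebra.} We use the following result.

\begin{thm}[\cite{Fi}, see also \cite{SZ1}]\label{fialowski}
Let $\g$ be a graded Lie algebra with $\dim\g_k=1$ for all $k\geq1$ and $[\g_1,\g_k]=\g_{k+1}$ for all $k\geq2$. Then $\g$ is isomorphic, as a graded algebra, to $W_+$ or to one of two solvable algebras ${\mathfrak m}_0$, ${\mathfrak m}_2$. In the last two, $[\g_3,\g_4]=0$.
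\end{thm}

\begin{prp}\label{witt}
Let $L$ be an infinite-dimensional graded Lie algebra of finite width without commuting pairs. Divide all degrees by their greatest common divisor. Then some tail of $L$ is isomorphic to a tail of $W_+$.
\end{prp}

\begin{proof}
Let $n\neq k$, with $L_n$ and $L_k$ non-zero. The kernel of $L_n\otimes L_k\to L_{n+k}$ contains no non-zero decomposable tensors. Comparing its codimension with the dimension of the Segre variety, we get
$$\dim L_{n+k}\geq\dim L_n+\dim L_k-1 .$$
If $\dim L_n\geq2$, take $k>n$ with $L_k\neq0$; the dimensions of the $L_{k+jn}$ are then unbounded. So $L$ has width one. Its set of degrees is infinite, has greatest common divisor one, and is closed under sums of distinct elements. Hence $\dim L_n=1$ for all $n\geq n_0$, for some $n_0$.

\emph{Step 1: choice of a basis.} By Theorem \ref{fialowski}, $\bigoplus_{k\geq1}L_{nk}\cong W_+$ for every $n\geq n_0$. The graded automorphisms of $W_+$ are the maps $e_k\mapsto\lambda^ke_k$. So each non-zero $y\in L_n$ determines unique non-zero elements $y^{[k]}\in L_{nk}$ with
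$$y^{[1]}=y,\qquad[y^{[k]},y^{[l]}]=n(l-k)\,y^{[k+l]} .$$
By uniqueness, $(\lambda y)^{[k]}=\lambda^ky^{[k]}$ and $(y^{[k]})^{[l]}=y^{[kl]}$.

Put $n=n_0$, and choose non-zero $v\in L_n$ and $w\in L_{n+1}$ with $v^{[n+1]}=w^{[n]}$. For each $k\geq n_0$ there is a unique $e_k\in L_k$ with
$$e_k^{[n]}=v^{[k]},\qquad e_k^{[n+1]}=w^{[k]} .$$
Indeed, take $0\neq y\in L_k$ and write $y^{[n]}=\alpha v^{[k]}$, $y^{[n+1]}=\beta w^{[k]}$. Then $\alpha^{n+1}=\beta^n$, and $e_k=(\alpha/\beta)y$ is the only solution. Uniqueness gives $e_k^{[l]}=e_{kl}$. Thus, if we write
$$[e_i,e_j]=\bigl(j-i+\varepsilon(i,j)\bigr)e_{i+j}\qquad(i,j\geq n_0),$$
then $\varepsilon(i,j)=0$ whenever $\gcd(i,j)\geq n_0$.

\emph{Step 2: $\varepsilon=0$.} Fix $i,j\geq n_0$ and put $P=n_0!\,(ij(i+j))^2$. Let $a$ be a positive multiple of $P$, and let $i'=i+kP$, $j'=j+lP$ with $k,l\geq0$. The greatest common divisors of $a$ with $i'$, $j'$ and $i'+j'$ are all at least $n_0$. So the Jacobi identity for $e_a,e_{i'},e_{j'}$ gives
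\begin{equation}\label{eps}
(i'+j'-a)\,\varepsilon(i',j')=(i'-a)\,\varepsilon(i'+a,j')+(j'-a)\,\varepsilon(i',j'+a).
\end{equation}

First let $k,l\geq1$. The integer $i'/i=1+kP/i$ is coprime to $P$. So $i'$ has a prime divisor $g\nmid P$, and necessarily $g>n_0$. Likewise $j'$ has a prime divisor $g'\nmid P$. If $g=g'$, then $\varepsilon(i',j')=0$. Otherwise choose $a>i'+j'$ with $g'\mid i'+a$ and $g\mid j'+a$. The right-hand side of \eqref{eps} vanishes, so again $\varepsilon(i',j')=0$.

Next let $k\geq1$, $l=0$, and put $\eta=\varepsilon(\,\cdot\,,j)$. Now \eqref{eps} says that
$$(i'+j-a)\,\eta(i')=(i'-a)\,\eta(i'+a).$$
Compute $\eta(i'+2a)$ by using this twice with step $a$, and once with step $2a$. We obtain
$$\eta(i')\,\frac{(i'+j-a)(i'+j)}{(i'-a)\,i'}=\eta(i')\,\frac{i'+j-2a}{i'-2a}$$
for infinitely many $a$. The two rational functions of $a$ have different values at infinity, so $\eta(i')=0$. The case $k=0$, $l\geq1$ is symmetric. Finally, \eqref{eps} with $k=l=0$ gives $\varepsilon(i,j)=0$.
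\end{proof}

\emph{Loop algebras.} The next statement is in the spirit of \cite{BSZ}.

\begin{prp}\label{loop}
Let $L$ be a just infinite graded Lie algebra with a homomorphism $\pi$ onto a finite-dimensional non-solvable Lie algebra. Then some tail of $L$ is isomorphic to $\bigoplus_{k\geq N}\s_{k\bmod m}\otimes t^k$, where $\s$ is a finite-dimensional simple Lie algebra with a $\Z/m$-grading.
\end{prp}

\begin{proof}
Passing to a quotient, we may assume that $\pi(L)=\s$ is simple. Put $\s^k=\pi(L_k)$. Since $\s$ is not nilpotent, $\s^k\neq0$ for infinitely many $k$. So the graded homomorphism $L\to\s\otimes\K[t]$ given by $y\mapsto\pi(y)t^k$ for $y\in L_k$ has infinite-dimensional image. It is therefore injective.

Let $E_k\subset\End(\s)$ be the span of the products $\ad\pi(y_1)\cdots\ad\pi(y_j)$ with homogeneous $y_i$ of total degree $k$. By Burnside's theorem $\sum_{k\geq1}E_k=\End(\s)$. The matrix algebra $\End(\s)$ has a multilinear central polynomial which is not an identity \cite{Ra}. Evaluating it on elements of the $E_k$, we find that $1\in E_h$ for some $h\geq1$. Hence $\s^k\subset\s^{k+h}$ for all $k$. For large $k$ the space $\s^k$ therefore depends only on the class $\bar k\in\Z/h$; denote it by $\s^{\bar k}$.

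The external direct sum $\tilde\s=\bigoplus_{\bar k}\s^{\bar k}$ is a $\Z/h$-graded Lie algebra. The group $\mu_h$ of $h$-th roots of unity acts on it, $\omega$ multiplying $\s^{\bar k}$ by $\omega^k$. The summation map $\rho:\tilde\s\to\s$ is a surjective homomorphism, and the kernels of the maps $\rho\circ\omega$ have zero intersection. So $\tilde\s$ is a direct sum of copies of $\s$, permuted transitively by $\mu_h$. Let $\mu_m$ be the stabilizer of $\ker\rho$. It acts on $\s$ and defines a $\Z/m$-grading. The $\mu_h$-module $\tilde\s$ is induced from the $\mu_m$-module $\s$. Therefore $\rho$ maps the eigenspace $\s^{\bar k}$ onto $\s_{k\bmod m}$, as required.
\end{proof}

\emph{Primitive Lie algebras.} We also need Cartan's theorem, in the algebraic form proved by Guillemin.

\begin{thm}[\cite{Gu}]\label{cartan}
Let $\g$ be an infinite-dimensional linearly compact Lie algebra with a maximal open subalgebra that contains no non-zero ideal of $\g$. Then $\g$ is isomorphic to one of the Lie algebras of formal vector fields $W_n$ $(n\geq1)$, $S_n$, $CS_n$ $(n\geq2)$, $H_{2n}$, $CH_{2n}$, $K_{2n+1}$ $(n\geq1)$.
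\end{thm}

Each of these has a standard grading $\g=\prod_{j\geq-2}\g_j$ in which $\bigoplus_{j\geq1}\g_j$ is generated by $\g_1$ and $\g_2$. Except for $W_1=\K[[\tau]]\partial_\tau$, the dimensions of the $\g_j$ tend to infinity.

We can now prove the conjecture.

\begin{thm}\label{main}
Let $L$ be a just infinite graded Lie algebra of finite width.

{\rm (1)} If $L$ is solvable, then some tail of $L$ is abelian.

{\rm (2)} If $L$ is not solvable, then some tail of $L$ is isomorphic, as a graded Lie algebra, either to $\bigoplus_{k\geq N}\s_{k\bmod m}\otimes t^k$ for a $\Z/m$-graded finite-dimensional simple Lie algebra $\s$, or to a tail of $W_+$ with its degrees multiplied by a positive integer.
\end{thm}

\begin{proof}
In case (1) the last non-zero term of the derived series is an abelian graded ideal of finite codimension, so it contains a tail.

Let $L$ be non-solvable, of width $d$. If some tail has no commuting pairs, Proposition \ref{witt} applies to it and we are done. Assume from now on that every tail contains a commuting pair.

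Take a commuting pair $x,u$. If neither element is nilpotent, condition (b) of Theorem \ref{differentiator} holds. If one of them is nilpotent, Theorem \ref{nilpotent} gives an element satisfying condition (a). In both cases Theorem \ref{subalgebra} provides a subalgebra of finite codimension which is not open. Let $M_0$ be maximal among such subalgebras, and let $M$ be a minimal subalgebra properly containing $M_0$. Then $M_0$ is a maximal subalgebra of $M$, and $M$ contains a tail $L_{\geq n}$. This tail is just infinite by Lemma \ref{tails}.

Define $M_{j+1}=\{y\in M_j \mid [y,M]\subset M_j\}$ for $j\geq0$. These subalgebras have finite codimension, and $I=\bigcap_jM_j$ is the largest ideal of $M$ contained in $M_0$. The Lie algebra $\g=\varprojlim M/M_j$ is linearly compact and contains $M/I$ as a dense subalgebra. The closure of the image of $M_0$ is a maximal subalgebra of $\g$. It is open in the topology of $\g$ and contains no non-zero ideal.

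Suppose that $\g$ is infinite-dimensional. Then $I\cap L_{\geq n}$ has infinite codimension in $L_{\geq n}$, so it is zero and $L_{\geq n}$ embeds into $\g$. The algebra $\g$ is on the list of Theorem \ref{cartan}. By density, each vector in a homogeneous basis of $\g_1\oplus\g_2$ is the lowest term of the image of some element of $M$. These finitely many elements lie in $L_1\oplus\dots\oplus L_c$ for some $c$. Their brackets of length at most $k$ lie in $L_1\oplus\dots\oplus L_{ck}$, and their images have lowest terms spanning $\g_1,\dots,\g_k$. Thus
$$\dim\g_1+\dots+\dim\g_k\leq dck\qquad\text{for all }k,$$
which forces $\g\cong W_1$. But commuting elements of $W_1$ are proportional, whereas $L_{\geq n}$ contains a commuting pair. This is a contradiction.

So $M/I$ is finite-dimensional. Let $\pi:L_{\geq n}\to M/I$ be the natural map. Since $I\subset M_0$ contains no tail of $L$, we have $\pi(L_k)\neq0$ for infinitely many $k$. As in the proof of Proposition \ref{loop}, $L_{\geq n}$ then embeds into $\pi(L_{\geq n})\otimes\K[t]$. The tail $L_{\geq n}$ is not solvable, so neither is $\pi(L_{\geq n})$. Proposition \ref{loop}, applied to $L_{\geq n}$, finishes the proof.
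\end{proof}

\begin{cor}
A just infinite graded Lie algebra $L$ of finite width satisfies a polynomial identity, and the sequence $\dim L_n$ is eventually periodic.
\end{cor}

\begin{proof}
Abelian algebras, loop algebras and $W_+$ satisfy polynomial identities, and $L$ is an extension of a nilpotent algebra by a subalgebra of one of these. Periodicity is clear in case (2) of Theorem \ref{main}. In case (1), an abelian tail $L_{\geq N}$ is a finitely generated graded module over the enveloping algebra of the finite-dimensional algebra $L/L_{\geq N}$. Its Hilbert series is therefore rational, and a bounded sequence of integers with a rational generating function is eventually periodic.
\end{proof}

\begin{rem}
The grading is essential to our argument. We make no claim about ungraded residually nilpotent Lie algebras of finite width, whose associated graded algebras need not be just infinite.
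\end{rem}

\end{document}
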